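\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Structure and Measure of Self-Affine Tiles with Real Matrices and Real Digits
\footnotetext{Math Subject Classifications. 28A80, 52C22.}
\footnotetext{Keywords. Self-affine tiles, expanding matrices, digit sets, Lebesgue measure, periodic tilings.}}
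\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $B$ be a real expanding $n\times n$ matrix, let $\D\subset\R^n$ have $|\det B|$ elements, and let $K$ be the compact set with $BK=K+\D$. We prove that if $K$ has positive Lebesgue measure, then $(B,\D)$ arises from an integer matrix and an integer digit set by shearing along a flag of invariant subspaces. No arithmetic hypothesis and no finite local complexity are assumed. It follows that a real expanding matrix is the expansion of a self-affine tile if and only if its characteristic polynomial has integer coefficients. We also express the Lebesgue measure of $K$ as an explicit covolume times the measure of an integral tile, and we show that every self-affine tile with real data admits a periodic tiling.
\end{abstract}

\section{Introduction}

Let $B\in M_n(\R)$ be \emph{expanding}, meaning that its spectrum lies outside the closed unit disc, and let $\D\subset\R^n$ be a finite \emph{digit set} containing $0$. The \emph{self-affine set} of the pair $(B,\D)$ is
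$$K=K(B,\D)=\Big\{\sum_{j\ge1}B^{-j}d_j:\ d_j\in\D\Big\},$$
the only non-empty compact solution of $BK=K+\D$. Put
$$\D_k=\D+B\D+\dots+B^{k-1}\D,\qquad \D_\infty=\bigcup_{k\ge1}\D_k .$$
Throughout the paper we assume that $\card(\D)=|\det B|=m$. If the Lebesgue measure $|K|$ is positive, then $K$ is a \emph{self-affine tile} and we call $(B,\D)$ a \emph{tile pair}. A pair is \emph{integral} if $B\in M_n(\Z)$ and $\D\subset\Z^n$. A set $\Lambda$ is a \emph{tiling set} for $K$ if $\sum_{\lambda\in\Lambda}\one_{K+\lambda}=1$ a.e., and it is \emph{periodic} if it is a finite union of cosets of a lattice. The basic facts are due to Lagarias and Wang.

\begin{theorem}[\cite{LW1}]\label{t-LW}
$(B,\D)$ is a tile pair if and only if, for each $k$, the $m^k$ sums defining $\D_k$ are distinct, and $\D_\infty$ is uniformly discrete. In that case $K$ is the closure of its interior, $|\partial K|=0$, and $K$ has a tiling set.
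\end{theorem}

Integral pairs are by now well understood. Their measure is an integer \cite{LW2} and can be computed \cite{GY,BK}, and their tile digit sets were recently characterized by An and He \cite{AH}, following Li and Rao \cite{LR}. Much less is known for real pairs. On the line, the digits of a tile are integers after rescaling \cite{Ke,LW4}. This fails in the plane: Kenyon \cite{Ke} observed that $B=3I$ and the digit set $\{-1,0,1\}^2$ still give a tile when one row of digits is shifted by an irrational amount. The resulting substitution tilings have infinitely many local configurations. The known restrictions on the expansion of a self-affine tiling in general dimension, due to Kenyon and Solomyak \cite{KS} and Kwapisz \cite{Kw} after work of Thurston, assume finitely many local configurations, and so do not apply. To our knowledge, it was not known in general that the eigenvalues of $B$ are algebraic. Fu and Gabardo \cite{FG} asked for the value of $|K|$ for real pairs. They showed that $|K|^{-1}$ is the upper Beurling density of the counting measure $\mu$ of the digit expansions, which leaves open how to evaluate either number. We consider the following.

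\medskip
{\bf Question.} Which real pairs $(B,\D)$ are tile pairs, and what is then the value of $|K(B,\D)|$?
\medskip

The answer is that shearing, as in Kenyon's example, is the only source of non-integral tiles.

\begin{definition}\label{d-flag}
A \emph{lattice flag} for $(B,\D)$ consists of $B$-invariant subspaces $\{0\}=V_0\subsetneq V_1\subsetneq\dots\subsetneq V_r=\R^n$ and lattices $L_i$ in $V_i/V_{i-1}$ with the following properties. Here $\pi_i:\R^n\to\R^n/V_i$ is the quotient map and $B_i$ is the map induced by $B$ on $V_i/V_{i-1}$.
\begin{enumerate}[(a)]
\item $B_iL_i\subset L_i$.
\item Each fibre of the natural map $\pi_{i-1}(\D)\to\pi_i(\D)$ has exactly $|\det B_i|$ points and lies in a coset of $L_i$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{t-flag}
Every tile pair has a lattice flag.
\end{theorem}

This determines the matrices that occur.

\begin{theorem}\label{t-matrix}
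An expanding matrix $B\in M_n(\R)$ belongs to some tile pair if and only if its characteristic polynomial has integer coefficients.
\end{theorem}

Hence the matrix of a tile is similar to an integer matrix if it is diagonalizable over $\C$ or if $n\le3$. For $n=4$ it need not even be similar to a rational matrix (Example \ref{ex-4}).

A lattice flag produces an integral pair. For each $b\in\pi_i(\D)$ choose a point $s_i(b)\in\pi_{i-1}(\D)$ above it, with $s_i(0)=0$, and set
$$d^\circ=\big(\pi_{i-1}d-s_i(\pi_id)\big)_{i=1}^r\in L_1\oplus\dots\oplus L_r,\qquad d\in\D .$$
The map $d\mapsto d^\circ$ is injective, since $\pi_{r-1}d,\dots,\pi_0d$ can be recovered in turn. In bases of the $L_i$, the matrix $B^\circ=B_1\oplus\dots\oplus B_r$ and the set $\D^\circ=\{d^\circ:d\in\D\}$ form an integral pair, the \emph{straightened pair}. Let $\Delta$ be the product of the covolumes of the $L_i$, where $V_i/V_{i-1}$ is identified with $V_i\cap V_{i-1}^\perp$.

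\begin{theorem}\label{t-measure}
If $(B,\D)$ has no lattice flag, then $|K(B,\D)|=0$. If it has one, then
$$|K(B,\D)|=\Delta\,|K(B^\circ,\D^\circ)|\in\Delta\Z .$$
When $B$ and $\D$ have algebraic entries, a finite algorithm computes $|K(B,\D)|$ exactly.
\end{theorem}

Together with \cite{AH}, this characterizes all real tile digit sets. It also evaluates the Beurling density in \cite{FG}.

A general translational tile need not tile periodically, as shown by Greenfeld and Tao \cite{GT2} in high dimensions and in \cite{OA} in dimension three. Lagarias and Wang conjectured that integral self-affine tiles do \cite{LW2}, and proved it when $\D$ is a complete set of residues modulo $B$ \cite{LW3}. An and He \cite{AH} proved it for integral tiles in the plane. The structure behind Theorem \ref{t-flag} allows us to treat arbitrary real pairs.

\begin{theorem}\label{t-periodic}
Every self-affine tile in $\R^n$ has a periodic tiling set.
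\end{theorem}

The main difficulty is that $\D_\infty$ may generate a group of infinite rank, so there is no lattice to work in. We show first that $\D_\infty$ is nevertheless annihilated, up to density zero, by a finite product of difference operators. A minimal relation of this kind yields an invariant lattice in a subspace, and Gauss's lemma then forces the digits to be evenly fibred over that subspace. Several ingredients come from the theory of translational tilings. The dilation lemma goes back to Tijdeman \cite{Ti}, and we use the measurable version of \cite{GGRT}. Its use to confine a spectral measure to subgroups is due to Bhattacharya \cite{Bh}; see also \cite{GT1}. The dilation of annihilating polynomials is an idea of Kari and Szabados \cite{KSz}. Fibred digit sets, and the construction of tilings by induction along the fibres, appear for complete residue systems in the quasi-product forms of \cite{LW3}.

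The rest of the paper has six sections. Section 2 gathers the auxiliary results. Section 3 constructs the annihilator, and Section 4 proves Theorem \ref{t-flag}. Theorems \ref{t-measure} and \ref{t-matrix} are proved in Section 5, and Theorem \ref{t-periodic} in Section 6. Section 7 evaluates the measure for a planar family with four real parameters.

\section{Preliminaries}

This section fixes the notation for group rings and records the facts about tilings and integral pairs that are needed later.

We write elements of the group ring $\C[\R^n]$ as finite sums $p=\sum p(x)z^x$, and $\|p\|_1,\|p\|_2$ are the norms of the coefficient sequence. For a finite set $F$, let $[F]=\sum_{x\in F}z^x$. For a linear map or a scalar $A$, let $A_*p=\sum p(x)z^{Ax}$; this defines a ring homomorphism. The ring acts on functions by $(z^xf)(y)=f(y-x)$. For a tile pair, Theorem \ref{t-LW} gives
$$[\D_{k+N}]=[\D_k]\cdot B^k_*[\D_N],$$
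and $(B^k,\D_k)$ is again a tile pair with the same tile.

\begin{lemma}[cf. \cite{GGRT}]\label{l-dil}
Let $p\in\Z[\R^n]$ have non-negative coefficients with sum $m$, and let $f$ be a measurable function with non-negative integer values. If $pf=1$ a.e., then $(r_*p)f=1$ a.e. for every positive integer $r$ coprime to $m$.
\end{lemma}
\begin{proof}
We may assume that $r$ is prime. Then $r_*p\equiv p^r\pmod r$, so $(r_*p)f\equiv m^{r-1}\equiv1\pmod r$, and $(r_*p)f\ge1$. Equality follows from $p(r_*p)f=(r_*p)1=m$.
\end{proof}

Let $\mathcal O$ be the ring of integers of a number field and $H$ a torsion-free abelian group. The \emph{content} of an element of $\mathcal O[H]$ is the ideal generated by its coefficients. Gauss's lemma says that content is multiplicative; it follows by localizing at each prime $\mathfrak p$, since $(\mathcal O/\mathfrak p)[H]$ is a domain.

If $U$ is a $\Q$-linear subspace of $\R^n$, the \emph{classes} of a finite set $F$ modulo $U$ are its non-empty intersections with cosets of $U$. Let $g_U(F)$ be the greatest common divisor of their cardinalities. By Gauss's lemma in $\Z[\R^n/U]$,
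\begin{equation}\label{e-gauss}
g_U(F+F')=g_U(F)\,g_U(F')\quad\text{if the sum $F+F'$ is direct.}
\end{equation}
Clearly $g_U(BF)=g_{B^{-1}U}(F)$. For a $B$-invariant real subspace $V$, we write $B_V$ for the restriction of $B$ and $\bar B$ for the map induced on $\R^n/V$.

\begin{lemma}\label{l-mult}
Let $(B,\D)$ be a tile pair and $V$ a $B$-invariant real subspace. A coset of $V$ contains at most $|\det B_V|^k$ points of $\D_k$.
\end{lemma}
\begin{proof}
Passing to $(B^k,\D_k)$, we may take $k=1$. Let $F$ be a class of $\D$ modulo $V$ and $x\in F$. The set $\sum_{j<t}B^j(F-x)\subset V$ is a translate of a subset of $\D_t$ with $\card(F)^t$ points. Balls in $V$ of a fixed small radius about these points are disjoint, and they lie in $B^t\Omega$ for a bounded set $\Omega\subset V$ independent of $t$. Hence $\card(F)^t\le C|\det B_V|^t$ for all $t$.
\end{proof}

\begin{theorem}\label{t-int}
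Let $(B,\D)$ be an integral pair.
\begin{enumerate}[(i)]
\item $|K|$ is an integer \cite{LW2}, and a finite algorithm computes it \cite{BK}.
\item If $\D$ is a complete set of residues modulo $B\Z^n$, then $|K|>0$ \cite{Ba}. If moreover $n=1$, then $|K|=\gcd(\D)$ \cite{GH}.
\end{enumerate}
\end{theorem}

\section{The autocorrelation of the digit expansions}

In this section $(B,\D)$ is a tile pair. Our aim is to find a product of difference operators that annihilates $\D_\infty$ up to density zero.

Let $M$ be the group generated by $\D_\infty$. It is a finitely generated module over the Noetherian ring $\Z[B]$, so all its $\Z[B]$-submodules are finitely generated over $\Z[B]$. Let $G$ be the $\Q$-span of $\{B^kd:k\in\Z,\ d\in\D\}$. We regard $G$ as a countable discrete group, with compact dual $\widehat G$. For a subgroup $\Gamma\subset G$, let $\Gamma^\perp\subset\widehat G$ be its annihilator, and write $v^\perp=(\Z v)^\perp$. For $p\in\C[G]$ and $\xi\in\widehat G$, put $p(\xi)=\sum_x p(x)\xi(x)$.

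Define
$$\eta_N(v)=m^{-N}\card\{(x,y)\in\D_N\times\D_N:\ x-y=v\}\le1 .$$
The decompositions $\D_{N+1}=\D_N+B^N\D=\D+B\D_N$ give $\eta_{N+1}(v)\ge\eta_N(v)$ and $\eta_{N+1}(Bv)\ge\eta_N(v)$. Thus $\eta=\lim\eta_N$ exists. It is positive definite and supported on $M$, with $\eta(0)=1$ and $\eta(Bv)\ge\eta(v)$. By uniform discreteness there are $\delta,C>0$ such that
\begin{equation}\label{e-eta}
\eta(v)=0\ \text{ for }0<|v|<\delta,\qquad \sum_{v\in\Omega}\eta(v)\le C\ \text{ for every unit ball }\Omega .
\end{equation}
By Bochner's theorem, $\eta(v)=\int\xi(v)\,d\nu(\xi)$ for a probability measure $\nu$ on $\widehat G$, and
\begin{equation}\label{e-l2}
\int|p|^2\,d\nu=\lim_{N\to\infty}m^{-N}\big\|p[\D_N]\big\|_2^2,\qquad p\in\C[G].
\end{equation}
Since $\eta$ is supported on $M$, the measure $\nu$ is invariant under translation by $M^\perp$. Let $o(v)$ be the order of $v$ in $G/M$, with the convention $1/\infty=0$. For $\theta$ distributed according to the Haar probability measure $\omega_M$ of $M^\perp$, the value $\theta(v)$ is uniform on the $o(v)$-th roots of unity, or on the circle if $o(v)=\infty$. Therefore
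\begin{equation}\label{e-haar}
\omega_M\{\theta:\xi\theta\in v^\perp\}\le1/o(v)\ \text{ for all }\xi,\qquad\text{and}\qquad\nu(v^\perp)\le1/o(v).
\end{equation}

The sequence $m^{-N}\|p[\D_N]\|_1$ is non-increasing. Its limit is a seminorm $\|p\|$ on $\C[G]$, and
\begin{equation}\label{e-norm}
\|pp'\|\le\|p\|_1\|p'\|,\qquad\|p\|\le m^{-k}\big\|p[\D_k]\big\|_1 .
\end{equation}
In particular $\I=\{p:\|p\|=0\}$ is an ideal. The objects $M,G,\nu,\I$ do not change when $(B,\D)$ is replaced by $(B^k,\D_k)$.

\begin{lemma}\label{l-I}
Let $p\in\C[G]$ and $k\ge1$.
\begin{enumerate}[(i)]
\item $p\in\I$ if and only if $p=0$ $\nu$-a.e.
\item $p\in\I$ if and only if $B^{-k}_*(p[\D_k])\in\I$. In particular $B_*\I\subset\I$.
\item If $p\in\I$, then the restriction of $p$ to any coset of $M$ lies in $\I$.
\item If $p\in\I\cap\Z[G]$ and every prime factor of the positive integer $r$ exceeds $\|p\|_1$, then $r_*p\in\I$.
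\end{enumerate}
\end{lemma}
\begin{proof}
The coefficients of $p[\D_N]$ are sums of subsets of the coefficients of $p$, so they lie in a finite set independent of $N$. Hence $\|p[\D_N]\|_1$ and $\|p[\D_N]\|_2^2$ are comparable, and (i) follows from (\ref{e-l2}). The formula for $[\D_{k+N}]$ gives $\|p\|=m^{-k}\|B_*^{-k}(p[\D_k])\|$, which proves the equivalence in (ii). Applying it to $B_*p$ with $k=1$ gives the inclusion. Part (iii) holds because $\D_N\subset M$.

For (iv) we may assume that $r$ is prime. The coefficients of $(r_*p)[\D_N]$ are congruent modulo $r$ to those of $p^r[\D_N]$, and have modulus at most $\|p\|_1<r$. They therefore vanish wherever those of $p^r[\D_N]$ do. Thus $\|r_*p\|\le\|p\|_1\|p^r\|=0$.
\end{proof}

\begin{lemma}\label{l-sub}
\begin{enumerate}[(i)]
\item Let $\Gamma\subset G$ be a finitely generated subgroup with $\nu(\Gamma^\perp)>0$. Then $\Gamma$ is discrete in $\R^n$, and $\nu((B\Gamma)^\perp)\ge\nu(\Gamma^\perp)$.
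\item If $v\ne0$ and $\nu(v^\perp)>0$, then $\sum_{i\ge0}1/o(B^{-i}v)<\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If $\Gamma$ is not discrete, then for every $t$ it contains a set $F$ of $t$ points with diameter less than $\delta$. By (\ref{e-eta}),
$$t=\int\big|[F]\big|^2d\nu\ge t^2\nu(\Gamma^\perp),$$
which is false for large $t$. Next, $\nu(\Gamma^\perp)$ is the limit of the averages of $\eta$ over large cubes in $\Gamma$, taken with respect to a basis. So the inequality follows from $\eta(Bv)\ge\eta(v)$.

(ii) Consider the finitely generated groups $\Gamma$ with $\nu(\Gamma^\perp)>0$ that contain $B^kv$ for some $k\ge0$. Their ranks are at most $n$ by (i), and we choose one of maximal rank. The sets $(B^j\Gamma)^\perp$, $j\ge0$, have measure at least $\nu(\Gamma^\perp)$, so two of them, with indices $j$ and $j+\ell$, meet in positive measure. The group $B^j\Gamma+B^{j+\ell}\Gamma$ then belongs to the family considered. By maximality, $B^\ell\Q\Gamma=\Q\Gamma$.

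As $\Gamma$ is discrete, the characteristic polynomial of $B^\ell$ on $\Q\Gamma$ is also its characteristic polynomial on $\R\Gamma$. It follows that $v$ has a minimal polynomial $h\in\Q[x]$ with respect to $B$, and that all roots of $h$ have modulus greater than $1$. The space $Y=\Q[B]v$ is invariant under $B^{-1}$. Fix a root $\lambda$ of $h$ and define $\varphi:Y\to\Q(\lambda)$ by $\varphi(f(B)v)=f(\lambda)$.

The norm of $\lambda^{-1}$ has modulus less than $1$, so $\lambda^{-1}$ is not an algebraic integer. Hence some $p$-adic absolute value has an extension $|\cdot|_{\mathfrak p}$ to $\Q(\lambda)$ with $|\lambda|_{\mathfrak p}<1$. Since $M\cap Y$ is finitely generated over $\Z[B]$, the function $|\varphi|_{\mathfrak p}$ is bounded on it by a constant $C$. If $tB^{-i}v\in M$ for a positive integer $t$, we obtain $1/t\le|t|_{\mathfrak p}\le C|\lambda|_{\mathfrak p}^i$.
\end{proof}

The tiling property of $K$ enters through the next lemma.

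\begin{lemma}\label{l-count}
The union of the sets $(mB^{-i}d)^\perp$, over $i\ge1$ and $d\in\D\setminus\{0\}$, has full $\nu$-measure.
\end{lemma}
\begin{proof}
Let $E_k$ be the closed set obtained by restricting this union to $i\le k$. Fix $k$, and put
$$K_k=B^{-k}K\subset K,\qquad\kappa_k(v)=\frac{|K_k\cap(K_k+v)|}{|K_k|},\qquad\Phi_N=[\D_N]\one_{K_k}.$$
For $v\in G$,
$$\frac1{m^N|K_k|}\int\Phi_N\cdot z^v\Phi_N=\sum_w\eta_N(w)\kappa_k(v-w)\ \longrightarrow\ \eta^{(k)}(v):=\sum_w\eta(w)\kappa_k(v-w).$$
The function $\eta^{(k)}$ is positive definite, and $\eta^{(k)}(0)=1$ because the sets $K+x$, $x\in\D_N$, are essentially disjoint. So it is the Fourier transform of a probability measure $\nu_k$ on $\widehat G$, and
\begin{equation}\label{e-nuk}
\int|p|^2d\nu_k=\lim_{N\to\infty}\frac1{m^N|K_k|}\int|p\Phi_N|^2 .
\end{equation}
By (\ref{e-eta}) and dominated convergence, $\eta^{(k)}\to\eta$ pointwise. Hence $\nu_k\to\nu$ weakly.

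We claim that $\nu_k(E_k)=1$. Let $\Lambda_0\ni0$ be a tiling set for $K$. Then $\Lambda=B^N\Lambda_0+\D_N$ is another one. The function $\Phi=\sum_{\lambda\in\Lambda}\one_{K_k+\lambda}$ satisfies, almost everywhere,
$$\Phi_N=\Phi\,\one_{B^NK},\qquad\Big(\prod_{i=1}^k[B^{-i}\D]\Big)\Phi=1 .$$
Apply Lemma \ref{l-dil} to the $k$ factors, one at a time. For any positive integers $r_i\equiv1\pmod m$, the product $P=\prod_i[r_iB^{-i}\D]$ satisfies $P\Phi=1$. Let $w\in G$ and $p=(z^w-1)P$, so that $p\Phi=0$. Then $p\Phi_N$ is bounded by $\|p\|_1$ and vanishes a.e. outside the $R$-neighbourhood of $B^N\partial K$, where $R$ depends only on $p$. This neighbourhood has measure $o(m^N)$, since $|\partial K|=0$ and $B^{-N}\to0$. By (\ref{e-nuk}), $p=0$ $\nu_k$-a.e.

Thus $\nu_k$-almost every non-trivial character $\xi$ satisfies
$$\prod_{i=1}^k\ \sum_{d\in\D}\xi(B^{-i}d)^{1+mt_i}=0\qquad\text{for all }t_1,\dots,t_k\ge0 .$$
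Take Ces\`aro means in each $t_i$. If $\xi\notin E_k$, only the terms $d=0$ survive, and we get $1=0$. Since the trivial character lies in $E_k$, the claim is proved.

Now let $v\in G\setminus\{0\}$ and $\varepsilon=\diam K_k$. A point $w$ is within distance $\varepsilon$ of at most $1+2\varepsilon/|v|$ multiples of $v$. The $\varepsilon$-neighbourhood of the segment $[0,Tv]$ has $\eta$-mass at most $C(1+T|v|)$ by (\ref{e-eta}). Therefore
$$\nu_k(v^\perp)=\lim_{T\to\infty}\frac1T\sum_{t=1}^T\eta^{(k)}(tv)\le C(|v|+2\varepsilon),$$
with $C$ independent of $k$ and $v$. Choose $\rho<1$ such that the operator norm of $B^{-i}$ is $O(\rho^i)$. Then $\nu_k((mB^{-i}d)^\perp)\le C\rho^i$ for $i\le k$. Together with the claim, this gives $\nu_k(E_j)\ge1-C\rho^j$ for $j\le k$. As $E_j$ is closed, $\nu(E_j)\ge1-C\rho^j$, and we let $j\to\infty$.
\end{proof}

\begin{proposition}\label{p-ann}
There are non-zero vectors $v_1,\dots,v_h\in M$ with $\prod_j(z^{v_j}-1)\in\I$. Equivalently, $\nu(\bigcup_jv_j^\perp)=1$.
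\end{proposition}
\begin{proof}
Let $\mathcal U$ be the set of vectors $v=mB^{-i}d$, with $i\ge1$ and $d\in\D\setminus\{0\}$, for which $\nu(v^\perp)>0$. Each has finite order $o(v)$ by (\ref{e-haar}). Lemma \ref{l-sub}(ii), used once for each digit, gives $\sum_{v\in\mathcal U}1/o(v)<\infty$. Choose a finite set $\mathcal U_0\subset\mathcal U$ such that the sum over $\mathcal U\setminus\mathcal U_0$ is less than $1$.

By Lemma \ref{l-count} and the $M^\perp$-invariance of $\nu$, for $\nu$-almost every $\xi$ we have $\xi\theta\in\bigcup_{v\in\mathcal U}v^\perp$ for $\omega_M$-almost every $\theta$. By (\ref{e-haar}), the vectors outside $\mathcal U_0$ cannot account for all these $\theta$. So $\xi\theta\in v^\perp$ for some $\theta\in M^\perp$ and some $v\in\mathcal U_0$, and then $\xi(o(v)v)=1$. The vectors $o(v)v$, $v\in\mathcal U_0$, have the required property.
\end{proof}

\section{The structure of tile digit sets}

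We now extract an invariant lattice from Proposition \ref{p-ann}, first for a power of $B$ and then for $B$ itself. A $\Q$-subspace $W\subset G$ is said to be of \emph{lattice type} if $\dim_\Q W=\dim_\R\R W$. Every finitely generated subgroup of such a space is discrete.

\begin{proposition}\label{p-main}
Let $(B,\D)$ be a tile pair. There are $\ell\ge1$ and a non-zero subspace $W\subset G$ of lattice type, with $B^\ell W=W$, such that the following hold for $V=\R W$.
\begin{enumerate}[(i)]
\item $W\cap M$ is a lattice in $V$.
\item Every class of $\D_\ell$ modulo $W$ has exactly $|\det(B^\ell)_V|$ elements.
\item If $V=\R^n$, then $M$ is a lattice, and $z^v-1\in\I$ for all $v$ in a subgroup of finite index of $M$.
\end{enumerate}
\end{proposition}
\begin{proof}
{\bf Step 1: Choice of $W$.} A \emph{cover} is a finite family $\mathcal C$ of non-zero finitely generated subgroups $\Gamma\subset G$, each with $\nu(\Gamma^\perp)>0$, such that $\nu(\bigcup_\Gamma\Gamma^\perp)=1$. Whenever we form new families below, members with $\nu(\Gamma^\perp)=0$ are discarded. Covers exist by Proposition \ref{p-ann}, and the spaces $\Q\Gamma$ are of lattice type by Lemma \ref{l-sub}(i).

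Let $t_j$ be the number of distinct spaces $\Q\Gamma$, $\Gamma\in\mathcal C$, of dimension $j$. Fix a cover for which $(t_1,\dots,t_n)$ is lexicographically least. Let $r$ be the smallest dimension that occurs, and let $\mathcal W$ be the set of the spaces $\Q\Gamma$ of dimension $r$.

The condition $\nu(\bigcup_\Gamma\Gamma^\perp)=1$ says that all products $\prod_\Gamma(z^{v_\Gamma}-1)$, with $v_\Gamma\in\Gamma$, lie in $\I$. Since $B_*\I\subset\I$, the groups $B\Gamma$ also form a cover. Hence so do the groups $\Gamma+B\Gamma'$ with $\Gamma,\Gamma'\in\mathcal C$. Their spans have dimension at least $r$, and those of dimension $r$ belong to $\mathcal W\cap B\mathcal W$. Minimality forces $B\mathcal W=\mathcal W$.

Fix $W\in\mathcal W$. Replacing $(B,\D)$ by some $(B^\ell,\D_\ell)$, we may assume that $BW=W$. Put $L=W\cap M$. It is a finitely generated $\Z[B]$-module. It spans $W$ over $\Q$, because by (\ref{e-haar}) each member of a cover lies in $\Q M$.

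\medskip
{\bf Step 2: Localization.} Let $\mathcal S$ be the set of finite products of elements $z^u-1$ with $u\in G\setminus W$. Define the ideal
$$\J=\{p\in\C[G]:\ sp\in\I\text{ for some }s\in\mathcal S\}.$$
It has the following four properties.
\begin{enumerate}[(J1)]
\item $1\notin\J$.
\item $p\in\J$ if and only if $B_*^{-k}(p[\D_k])\in\J$. Also $B_*\J\subset\J$.
\item There is an integer $t\ge1$ such that $z^v-1\in\J$ for all $v\in L':=tL$.
\item If $p\in\J\cap\Z[G]$, then the restriction of $p$ to any coset of $L$ lies in $\J$.
\end{enumerate}

Suppose that $\prod_j(z^{u_j}-1)\in\I$ with all $u_j\notin W$. Replacing each $\Gamma\in\mathcal C$ that spans $W$ by the groups $\Gamma+\Z u_j$ gives a cover with a smaller $t_r$ and with $t_j=0$ for $j<r$. This contradiction proves (J1). Property (J2) follows from Lemma \ref{l-I}(ii), since $B_*\mathcal S=\mathcal S$.

For (J3), let $\Gamma_0$ be the intersection of the members of $\mathcal C$ that span $W$; it also spans $W$. Each remaining member contains a vector outside $W$, by the choice of $r$. Hence $z^v-1\in\J$ for $v\in\Gamma_0$. The set of all $v\in W$ with $z^v-1\in\J$ is therefore a $\Z[B]$-module spanning $W$. It contains a common multiple of the generators of $L$, and (J3) follows.

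For (J4), it suffices to treat cosets of $M$ and cosets of $W$ separately. Let $sp\in\I$ with $s\in\mathcal S$. A factor $z^u-1$ of $s$ with $o(u)=\infty$ is non-zero $\nu$-a.e. by (\ref{e-haar}), and may be dropped. Any other factor may be replaced by its multiple $z^{o(u)u}-1$. So we can take $s\in\Z[M]$, and Lemma \ref{l-I}(iii) settles the cosets of $M$.

Now write $p=\sum_ap_a$, with the $p_a$ supported on distinct cosets $x_a+W$. Choose $R\ge1$ divisible by all primes up to $\|sp\|_1$, and such that $R(x-x_a)\in L'$ for all $a$ and all $x$ in the support of $p_a$. Lemma \ref{l-I}(iv) gives $(1+jR)_*p\in\J$ for every $j\ge0$, because $(1+jR)_*s\in\mathcal S$. By (J3), this means that
$$\sum_a z^{jRx_a}p_a\in\J,\qquad j=0,1,2,\dots$$
The Vandermonde determinant $\prod_{a<b}(z^{Rx_b}-z^{Rx_a})$ is a monomial times an element of $\mathcal S$. By Cramer's rule, each $p_a$ lies in $\J$.

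\medskip
{\bf Step 3: An invariant character.} The index $\iota=[L:L']$ is finite, since $L$ is torsion-free of finite rank. By (J1) and (J3), there is a non-empty set $X$ of characters of $L/L'$ such that
$$\J\cap\C[L]=\{p\in\C[L]:\ p(\chi)=0\text{ for all }\chi\in X\}.$$
Since $B_*\J\subset\J$, the map $\chi\mapsto\chi\circ B$ sends $X$ into itself. After passing once more to a power of $B$, we may fix $\chi\in X$ with $\chi\circ B=\chi$. Its values lie in $\mathcal O=\Z[\exp(2\pi i/t)]$. Choose $e\in\C[L]$ that equals $1$ at $\chi$ and $0$ at all other characters of $L/L'$.

Let $q=[L:BL]$. We claim that
\begin{equation}\label{e-q}
|\det B_V|\le q<\infty,\quad\text{and }L\text{ is a lattice in $V$ if }q=|\det B_V|.
\end{equation}
Let $H_0$ be a lattice in $V$ that generates $L$ over $\Z[B]$, and put $H_j=H_0+BH_0+\dots+B^jH_0$. Then $L=H_0+BL$ and $H_{j+1}=H_0+BH_j$. The subgroups $H_0\cap BH_j$ of $H_0$ increase, and for large $j$ they equal $H_0\cap BL$. For such $j$,
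$$q=[H_0:H_0\cap BH_j]=[H_{j+1}:BH_j]=|\det B_V|\cdot[H_{j+1}:H_j].$$
If the last index is $1$, then $L=H_j$. This proves (\ref{e-q}).

\medskip
{\bf Step 4: $L$ is a lattice.} In each class $F$ of $\D_k$ modulo $W$ choose a point $x_F$, so that $F-x_F\subset L$. Define
$$f_F(Y)=\sum_{x\in(F-x_F)\cap Y}\chi(x)\quad(Y\in L/B^kL),\qquad \sigma_F=\sum_{x\in F-x_F}\chi(x).$$
For $p\in\C[L]$ and $Y=y+B^kL$, put $p_Y=\sum_{x\in L}p(y+B^kx)z^x$. The restriction of $B_*^{-k}p$ to the coset $B^{-k}y+L$ is $z^{B^{-k}y}p_Y$. Since $\chi\circ B=\chi$, we have
\begin{equation}\label{e-pY}
\chi(y)\,p_Y(\chi)=\sum_{x\in Y}p(x)\chi(x).
\end{equation}

Let $v\in L'$. By (J3) and (J2), $B_*^{-k}((z^v-1)[\D_k])\in\J$. Restrict this element to $B^{-k}(x_F+y)+L$. By (J4), we obtain $p_Y\in\J$ for $p=(z^v-1)[F-x_F]$. So $p_Y(\chi)=0$, and (\ref{e-pY}) gives $f_F(Y-v)=f_F(Y)$. Thus $f_F$ is constant on the orbits of $L'$ in $L/B^kL$. These orbits have $q^k/\iota_k$ elements, where $\iota_k=[L:L'+B^kL]$ divides $\iota$. Consequently
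\begin{equation}\label{e-div}
\iota\,\sigma_F\in q^k\mathcal O,\qquad\text{and}\qquad\card(F)\ge q^k/\iota\ \text{ if }f_F\not\equiv0 .
\end{equation}

For each $k$, some $f_F$ is not identically zero. Otherwise (\ref{e-pY}) would show that $e\,[F-x_F]_Y\in\J$ for all $F$ and $Y$. Then $e\,B_*^{-k}[\D_k]\in\J$, and (J2) gives $B_*^ke\in\J$. This is impossible, since $B_*^ke\in\C[L]$ takes the value $1$ at $\chi$.

By (\ref{e-div}) and Lemma \ref{l-mult}, $q^k\le\iota|\det B_V|^k$ for all $k$. By (\ref{e-q}), $q=|\det B_V|$ and $L$ is a lattice. This proves (i).

\medskip
{\bf Step 5: Divisibility.} Since $M/L$ is torsion-free, $L/tL$ embeds in $M/tM$. So $\chi$ extends to a character of $M/tM$, again denoted by $\chi$. Consider the ring homomorphism
$$\psi:\Z[M]\to\mathcal O[M/L],\qquad\psi(z^x)=\chi(x)z^{x+L}.$$
The coefficients of $\psi[\D_k]$ are the numbers $\chi(x_F)\sigma_F$, where $F$ runs over the classes of $\D_k$. Because $BW=W$ and $\chi\circ B=\chi$ on $L$, the coefficients of $\psi[B^j\D]$ are the numbers $\chi(B^jx_F)\sigma_F$, where $F$ runs over the classes of $\D$.

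Let $\mathfrak c$ be the ideal generated by the $\sigma_F$ for the classes of $\D$, and let $\Sigma$ be the sum of their moduli. From $\psi[\D_k]=\prod_{j<k}\psi[B^j\D]$ we deduce that
\begin{equation}\label{e-Sigma}
\|\psi[\D_k]\|_1\le\Sigma^k ,
\end{equation}
and, by Gauss's lemma, that $\psi[\D_k]$ has content $\mathfrak c^k$. Now (\ref{e-div}) gives $\iota\mathfrak c^k\subset q^k\mathcal O$ for every $k$. Comparing valuations and letting $k\to\infty$, we find that
\begin{equation}\label{e-qdiv}
\sigma_F\in q\mathcal O\quad\text{for every class $F$ of $\D$.}
\end{equation}

\medskip
{\bf Step 6: Conclusion.} We have $(z^v-\chi(v))e\in\J$ for every $v\in L$. As $L$ is a finitely generated group, there is a single $s\in\mathcal S$ such that $p=se$ satisfies $(z^v-\chi(v))p\in\I$ for all $v\in L$. Moreover $\|p\|>0$, since $e\notin\J$. Let $A_R$ be the average of $\overline{\chi(v)}z^v$ over a cube of side $R$ in $L$. Then $A_Rp-p\in\I$, so (\ref{e-norm}) gives
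$$\|p\|=\|A_Rp\|\le\|p\|_1\,m^{-k}\big\|A_R[\D_k]\big\|_1 .$$
For fixed $x\in L$ we have $\|z^xA_R-\chi(x)A_R\|_1\to0$ as $R\to\infty$. Hence $\|A_R[\D_k]\|_1\to\|\psi[\D_k]\|_1$. By (\ref{e-Sigma}), $0<\|p\|\le\|p\|_1(\Sigma/m)^k$ for all $k$, and so $\Sigma\ge m$.

On the other hand, $|\sigma_F|\le\card(F)$, and the cardinalities of the classes of $\D$ add up to $m$. Thus no class of $\D$ has $\sigma_F=0$. By (\ref{e-qdiv}), $\sigma_F/q$ is a non-zero algebraic integer, so some conjugate of $\sigma_F$ has modulus at least $q$. That conjugate is a sum of $\card(F)$ roots of unity, whence $\card(F)\ge q$. Lemma \ref{l-mult} gives the reverse inequality, and (ii) is proved.

Finally, suppose that $V=\R^n$. Then $q=m$, so $\D$ is a single class, $\D\subset W$ and $M=L$. All members of $\mathcal C$ have rank $n$ and lie in $\Q M=W$. Thus $z^v-1\in\I$ for every $v\in\Gamma_0$, which proves (iii).
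\end{proof}

We next remove the power $\ell$.

\begin{theorem}\label{t-fibre}
Let $(B,\D)$ be a tile pair. There are a $B$-invariant real subspace $V\ne\{0\}$ and a lattice $L$ in $V$, with $BL\subset L$, such that every class of $\D$ modulo $V$ has exactly $|\det B_V|$ elements and lies in a coset of $L$.
\end{theorem}
\begin{proof}
Take $\ell$ and $W$ from Proposition \ref{p-main}. For a $\Q$-subspace $U\subset G$ with $B^\ell U=U$, put $q(U)=|\det(B^\ell)_{\R U}|$. Call $U$ \emph{full} if it is of lattice type and every class of $\D_\ell$ modulo $U$ has $q(U)$ elements. By Lemma \ref{l-mult}, no class can have more. The space $W$ is full. By (\ref{e-gauss}),
\begin{equation}\label{e-cyc}
g_U(\D_\ell)=\prod_{j=0}^{\ell-1}g_{B^{-j}U}(\D).
\end{equation}
This product does not change when $U$ is replaced by $BU$, and neither does $q(U)$. Hence all the spaces $B^jW$ are full.

We show that the sum of two full spaces $U,U'$ is full. Let $x$ be uniformly distributed on $\D_\ell$, and let $h(U)$ be the conditional Shannon entropy of $x$ given $x+U$. This is the expected logarithm of the size of the class of $x$. So $h(U)\le\log q(U)$, with equality only if all classes have $q(U)$ elements. The pair $(x+U,x+U')$ determines $x+(U\cap U')$, and each of its entries determines $x+(U+U')$. Submodularity of entropy gives
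\begin{align*}
\log q(U)+\log q(U')&=h(U)+h(U')\le h(U+U')+h(U\cap U')\\
&\le\log q(U+U')+\log q(U\cap U')\le\log q(U)+\log q(U').
\end{align*}
The last inequality comes from $\R(U\cap U')\subset\R U\cap\R U'$. Since $B$ is expanding, it is strict unless these two spaces coincide. So they coincide, and counting dimensions shows that $U+U'$ is of lattice type. Also $h(U+U')=\log q(U+U')$, so $U+U'$ is full.

Therefore $U=\sum_{j<\ell}B^jW$ is full, and $BU=U$. Put $V=\R U$. By (\ref{e-cyc}), $g_U(\D)=|\det B_V|$. By Lemma \ref{l-mult}, the classes of $\D$ modulo $U$ have exactly $|\det B_V|$ elements, and they are also the classes modulo $V$. Each lies in a coset of $L=U\cap M$.

The finitely generated group $\sum_{j<\ell}B^j(W\cap M)\subset L$ spans $U$ and is mapped into itself by $B$. So $B$ has a characteristic polynomial with integer coefficients on $U$. The finitely generated $\Z[B]$-module $L$ is then a finitely generated group, and hence a lattice in $V$.
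\end{proof}

\begin{proof}[Proof of Theorem \ref{t-flag}]
Take $(V_1,L_1)=(V,L)$ from Theorem \ref{t-fibre}. If $V_1=\R^n$, we are done. Otherwise $\pi_1(\D)$ has $m/|\det B_V|=|\det\bar B|$ elements, and $K(\bar B,\pi_1\D)=\pi_1(K)$ has positive measure. So $(\bar B,\pi_1\D)$ is a tile pair in a smaller dimension, and we conclude by induction.
\end{proof}

\section{The Lebesgue measure of self-affine tiles}

The slices of a tile parallel to $V$ are built from a sequence of digit sets rather than from a single one. We begin with two lemmas on such sets.

A \emph{digit family} for $B$ is a finite indexed family $(E_a)_{a\in\mathcal A}$ of sets, each having $|\det B|$ elements and containing $0$. For $\omega\in\mathcal A^{\mathbb N}$ and a word $w=w_1\cdots w_k$, put
$$K_\omega=\Big\{\sum_{j\ge1}B^{-j}e_j:\ e_j\in E_{\omega_j}\Big\},\qquad E_w=B^{k-1}E_{w_1}+\dots+E_{w_k}.$$
Then $B^kK_{w\omega}=K_\omega+E_w$ and $K_{www\cdots}=K(B^k,E_w)$. We give $\mathcal A^{\mathbb N}$ the uniform Bernoulli measure. A \emph{common tiling set} is a set that is a tiling set for almost every $K_\omega$.

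\begin{lemma}\label{l-gen}
The function $\omega\mapsto|K_\omega|$ is upper semicontinuous. It equals its minimum $\tau$ almost everywhere. If $|K_\omega|=\tau>0$, then for every word $w$ the sum defining $E_w$ is direct and the sets $K_\omega+e$, $e\in E_w$, are essentially disjoint.
\end{lemma}
\begin{proof}
Upper semicontinuity holds because $K_\omega$ is continuous in the Hausdorff metric. We have $|K_{a\omega}|\le|K_\omega|$. Since the shift is measure-preserving and ergodic, $|K_\omega|$ equals a constant $\tau$ almost everywhere, hence on a dense set. By upper semicontinuity, $|K_\omega|\ge\tau$ everywhere. If $|K_\omega|=\tau$ and $w$ has length $k$, then
$$|K_\omega+E_w|=m^k|K_{w\omega}|\ge m^k|K_\omega|,$$
which gives the last assertion.
\end{proof}

We call $\tau$ the \emph{generic measure} of the family. For a family with one member $\D$, it is $|K(B,\D)|$.

Suppose now that $V$ is a $B$-invariant subspace, and that every class of every $E_a$ modulo $V$ has $|\det B_V|$ elements. Let $\pi$ be the projection onto $\R^n/V$, which we identify with $V^\perp$. The sets $\pi E_a$ form the \emph{base family}, for $\bar B$. For $b\in\pi E_a$, choose $x_{a,b}\in E_a$ above $b$. The sets $(E_a-x_{a,b})\cap V$, indexed by the pairs $(a,b)$, form the \emph{fibre family}, for $B_V$. Denote the generic measures of these families by $\bar\tau$ and $\tau_V$.

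\begin{lemma}\label{l-fub}
We have $\tau=\bar\tau\,\tau_V$. If $\tau>0$, and if $\bar\Lambda$ and $\Lambda_V$ are common tiling sets for the base and fibre families, then $\bar\Lambda+\Lambda_V$ is a common tiling set for $(E_a)$.
\end{lemma}
\begin{proof}
The sets of the base family are $\bar K_\omega=\pi K_\omega$, so $\tau=0$ if $\bar\tau=0$. Assume that $\bar\tau>0$. For almost every $\omega$, Lemma \ref{l-gen} applies to all shifts of $\omega$. Then almost every $y\in\bar K_\omega$ has a unique expansion $\sum\bar B^{-j}b_j$ with $b_j\in\pi E_{\omega_j}$. Under normalized Lebesgue measure on $\bar K_\omega$, the $b_j$ are independent and uniformly distributed.

The slice of $K_\omega$ above such a point $y$ is a translate of the set that the fibre family associates with the sequence $((\omega_j,b_j))_{j\ge1}$. This sequence is distributed according to the uniform Bernoulli measure on sequences of pairs. So, for almost every $\omega$, almost every slice has measure $\tau_V$, and Fubini's theorem gives the formula.

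In the same way, almost every slice tiles its coset of $V$ by $\Lambda_V$. Almost every coset of $V$ meets exactly one of the sets $K_\omega+\bar\lambda$, $\bar\lambda\in\bar\Lambda$. This proves the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-measure}]
The first assertion is Theorem \ref{t-flag}. We prove the formula by induction on the length $r$ of the flag. For $r=1$ it is a change of variables.

For $r>1$, the pair $(\bar B,\pi_1\D)$ has the lattice flag $(V_i/V_1)_{i\ge1}$. Its straightened pair is obtained from $(B^\circ,\D^\circ)$ by deleting the first block of coordinates. The fibre family of $\D$ along $V_1$ consists of the sets $(\D-s_1(b))\cap V_1$, $b\in\pi_1\D$. Written in the chosen basis of $L_1$, this is also the fibre family of $\D^\circ$ along the first block. The two generic measures therefore differ by the covolume of $L_1$. Lemma \ref{l-fub} and the induction hypothesis give the formula, and Theorem \ref{t-int}(i) shows that $|K(B^\circ,\D^\circ)|\in\Z$.

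It remains to describe the algorithm. In Theorem \ref{t-fibre} we may replace $L$ by the $\Z[B]$-module generated by the differences of digits in the same class. Indeed, if $V'\subset V$ is the real span of this module, then Lemma \ref{l-mult} gives $|\det B_V|\le|\det B_{V'}|$, so $V'=V$. By the Cayley--Hamilton theorem, this module is generated as a group by the vectors $B^j(d-d')$, with $j<n$ and $d,d'$ in the same class.

There is thus one candidate $(V,L)$ for each partition of $\D$. For algebraic data, linear algebra over a number field decides whether a candidate satisfies the conclusion of Theorem \ref{t-fibre}. If one does, we pass to the quotient and repeat. If at some stage none does, that quotient of $K$ has measure zero, and so has $K$. Otherwise we obtain a lattice flag, and Theorem \ref{t-int}(i) completes the computation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-matrix}]
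If $(B,\D)$ is a tile pair, the characteristic polynomial of $B$ is the product of those of the maps $B_i$ in a lattice flag. Each $B_i$ preserves a lattice, so the product lies in $\Z[x]$.

Conversely, suppose that the characteristic polynomial is $f_1\cdots f_r$, with $f_i\in\Z[x]$ monic and irreducible. The roots of $f_1$ are simple. Choosing one eigenvector for each, compatibly with complex conjugation, we obtain a real invariant subspace $V_1$ on which $B$ is similar to the companion matrix of $f_1$. Continuing in the quotient, we find a flag $(V_i)$ and lattices $L_i$ with $B_iL_i\subset L_i$.

Let $R_i\ni0$ be a complete set of residues of $L_i$ modulo $B_iL_i$. Lift each $R_i$ to $V_i$, sending $0$ to $0$, and let $\D$ be the sum of the lifts. Then $(V_i,L_i)$ is a lattice flag for $(B,\D)$, and we can take $\D^\circ=R_1\times\dots\times R_r$. Theorems \ref{t-int}(ii) and \ref{t-measure} give $|K(B,\D)|>0$.
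\end{proof}

\begin{corollary}
Let $(B,\D)$ be a tile pair.
\begin{enumerate}[(i)]
\item If $B$ is diagonalizable over $\C$, or if $n\le3$, then $B$ is similar to an integer matrix.
\item If the characteristic polynomial of $B$ is irreducible over $\Q$, then $(B,\D)$ becomes integral after a linear change of variables. This holds whenever $n=2$ and $B$ has non-real eigenvalues.
\item If $B=bI$, then $b$ is an integer. Thus a compact set of positive measure in $\R^n$ can be cut into $m\ge2$ translates of one homothetic copy of itself only if $m$ is an $n$-th power.
\end{enumerate}
\end{corollary}
\begin{proof}
A diagonalizable $B$ is similar to the direct sum of the companion matrices of the $f_i$. If $n\le3$ and $B$ has a repeated eigenvalue, all its eigenvalues are integers, and so is every entry of its Jordan form. In (ii), a lattice flag must have length one. In (iii), $(x-b)^n\in\Z[x]$ shows that $b$ is a rational algebraic integer.
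\end{proof}

\begin{example}\label{ex-4}
The matrix
$$B=\begin{pmatrix}\sqrt2&1\\0&\sqrt2\end{pmatrix}\oplus\begin{pmatrix}-\sqrt2&0\\0&-\sqrt2\end{pmatrix}$$
has characteristic polynomial $(x^2-2)^2$, so it is the expansion of a self-affine tile in $\R^4$. Its minimal polynomial $(x-\sqrt2)^2(x+\sqrt2)$ is not rational. Hence $B$ is not similar to a rational matrix.
\end{example}

\section{Periodic tilings by self-affine tiles}

To tile with $K$, we need one periodic set that serves for almost all of its slices. We construct it by induction, using the alternative $V=\R^n$ or $V\ne\R^n$ in Proposition \ref{p-main}.

\begin{lemma}\label{l-per}
If $V=\R^n$ in Proposition \ref{p-main}, then $K$ has a periodic tiling set $\Lambda$ such that every finite subset of $\Lambda$ lies in a translate of some $\D_N$.
\end{lemma}
\begin{proof}
Let $\Gamma\subset M$ be the sublattice given by Proposition \ref{p-main}(iii). Call $x$ a \emph{defect} of $\D_N$ if it lies in the support of $(z^v-1)[\D_N]$ for some $v$ in a fixed basis of $\Gamma$. There are $o(m^N)$ defects.

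Fix $R$. Since $K$ has interior points, the number of $y\in M$ for which $B^NK$ contains the ball of radius $R$ about $y$ is at least a constant times $m^N$ for large $N$. Hence there are $N_R$ and $y_R\in M$ for which this ball lies in $B^{N_R}K=K+\D_{N_R}$ and contains no defect. Along a sequence $R\to\infty$, the sets $\D_{N_R}-y_R\subset M$ converge pointwise to a set $\Lambda$. This set is $\Gamma$-invariant and has the stated properties.
\end{proof}

\begin{proposition}\label{p-fam}
Suppose that $B$ maps a lattice $L$ into itself, and that $(E_a)$ is a digit family in $L$ with generic measure $\tau>0$. Then the family has a periodic common tiling set.
\end{proposition}
\begin{proof}
We use induction on $n$, the case $n=0$ being trivial, and we take $L=\Z^n$. Replace $B$ by a power $B^N$, and the family by $(E_w)_{w\in\mathcal A^N}$, so that no quotient of two distinct eigenvalues is a root of unity. Then $B$ is a polynomial in $B^k$ for every $k\ge1$. So any subspace invariant under a power of $B$ is invariant under $B$.

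By Lemma \ref{l-gen}, $(B^k,E_w)$ is a tile pair for every word $w$ of length $k$, and its tile has measure at least $\tau$. Choose a sequence $\omega$ containing every letter, with $|K_\omega|=\tau$. As $w$ runs through the prefixes of $\omega$, the measures $|K(B^k,E_w)|$ tend to $\tau$ by upper semicontinuity. They are integers by Theorem \ref{t-int}(i). We can therefore fix a word $w$, of length $k$ and containing every letter, with $|K(B^k,E_w)|=\tau$. Apply Proposition \ref{p-main} to $(B^k,E_w)$, and let $\ell$ and $V$ be the result.

\medskip
{\bf Case I: $V=\R^n$.} Lemma \ref{l-per} gives a periodic tiling set $\Lambda$ for $K(B^k,E_w)$, and it has density $1/\tau$. Every finite subset of $\Lambda$ lies in a translate of some $E_{ww\cdots w}$. So, whenever $|K_{\omega'}|=\tau$, Lemma \ref{l-gen} shows that $\sum_{\lambda\in\Lambda}\one_{K_{\omega'}+\lambda}\le1$ a.e. This periodic function has mean $1$, so it equals $1$ a.e.

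\medskip
{\bf Case II: $V\ne\R^n$.} The space $V$ is $B$-invariant and is spanned by integer vectors. Put $q=|\det B_V|$, and let $u$ be the word $w$ repeated $\ell$ times. By Proposition \ref{p-main}(ii) and Lemma \ref{l-mult}, every class of $E_u$ modulo $V$ has $q^{k\ell}$ elements. By (\ref{e-gauss}),
$$q^{k\ell}=g_V(E_u)=\prod_{j=1}^{k\ell}g_V(E_{u_j}).$$
Lemma \ref{l-mult}, applied to $(B,E_a)$, shows that the classes of $E_a$ modulo $V$ have at most $q$ elements. As every letter occurs in $u$, all these classes have exactly $q$ elements.

The base and fibre families are therefore defined. They lie in the invariant lattices $\pi(\Z^n)$ and $V\cap\Z^n$, and their generic measures are positive by Lemma \ref{l-fub}. By induction they have periodic common tiling sets, and Lemma \ref{l-fub} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-periodic}]
We argue by induction on $n$. Take $V$ and $L$ from Theorem \ref{t-fibre}. The fibre family of $\D$ along $V$ lies in $L$, and it has positive generic measure by Lemma \ref{l-fub}. By Proposition \ref{p-fam}, it has a periodic common tiling set $\Lambda_V$. The base $\pi(K)$ is a self-affine tile of smaller dimension, or a point, so it has a periodic tiling set $\bar\Lambda$. By Lemma \ref{l-fub}, the periodic set $\bar\Lambda+\Lambda_V$ is a tiling set for $K$.
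\end{proof}

\section{The Lebesgue measure of a class of planar sets}

As a final illustration, we compute $|K|$ for a family in which both the matrix and the digits depend on real parameters.

\begin{proposition}
Let $\alpha,\beta\in\R$ and $u_0,u_1>0$, and put
$$B=\begin{pmatrix}2&\alpha\\0&2\end{pmatrix},\qquad\D=\{(0,0),\ (u_0,0),\ (\beta,1),\ (\beta+u_1,1)\}.$$
If $u_0=\gamma a_0$ and $u_1=\gamma a_1$, where $a_0,a_1$ are coprime odd positive integers, then $|K(B,\D)|=\gamma$. In all other cases, $|K(B,\D)|=0$.
\end{proposition}
\begin{proof}
Take $V=\R\times\{0\}$. The base is $K(2,\{0,1\})=[0,1]$. By Lemma \ref{l-fub}, $|K|$ is the generic measure $\tau$ of the family $E_0=\{0,u_0\}$, $E_1=\{0,u_1\}$ for the dilation $2$.

Suppose that $\tau>0$. Then $(4,2E_0+E_1)$ is a tile pair, so $u_0/u_1$ is rational by Theorem \ref{t-fibre}. Write $u_i=\gamma a_i$ with $a_0,a_1$ coprime positive integers, and rescale so that $\gamma=1$. Assume that $a_0$, say, is $2^j$ times an odd number, with $j\ge1$. Then $a_1$ is odd. Let $w$ consist of $j$ letters $1$ followed by the letter $0$. The element $[E_w]$ has the factors $1+z^{a_0}$ and $1+z^{2^ja_1}$.

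Since $(2^{j+1},E_w)$ is a tile pair, $[E_w]f=1$ a.e. for some function $f$ with non-negative integer values. Lemma \ref{l-dil} allows us to dilate the two factors by odd integers until they coincide. We obtain $(1+z^x)^2f'=1$ a.e. for some $x$ and some function $f'$ with non-negative integer values. The middle coefficient $2$ makes this impossible. Hence $a_0$ and $a_1$ are both odd.

Conversely, let $a_0,a_1$ be coprime and odd, and let $\gamma=1$. For each word $w$ of length $k$, the set $E_w$ is a complete set of residues modulo $2^k$. By Theorem \ref{t-int}(ii), $|K(2^k,E_w)|=\gcd(E_w)\ge1$. Periodic sequences are dense, so upper semicontinuity gives $\tau\ge1$. For $w=01$ we have $\gcd(E_w)=\gcd(2a_0,a_1)=1$, and hence $\tau=1$.
\end{proof}

By \cite{FG}, the upper Beurling density of the associated measure $\mu$ is $1/\gamma$ in the first case and infinite in the others, whatever the values of $\alpha$ and $\beta$.

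\end{document}
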